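\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\ii}{\mathrm i}
\newcommand{\Hb}{\mathrm{Hilb}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Arithmetic groups in the quantum monodromy of Hilbert schemes of points
on ADE resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
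We study the monodromy group of the equivariant quantum differential equation
of the Hilbert scheme of $m$ points on an ADE resolution. For general
parameters, its Zariski closure contains the special linear group. Now suppose
that $m$ and the rank are at least two, and that the equivariant parameter fixes
an exceptional curve. We prove that at every rational level with large enough
denominator, the monodromy group contains an arithmetic lattice of a special
unitary group of the whole solution space. In particular, it is not thin. The
opposite inclusion follows from an integrality theorem announced by
Bezrukavnikov and Okounkov.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $S$ be the minimal resolution of a surface singularity of type $A$, $D$ or
$E$. Maulik and Oblomkov \cite{MOb} expressed quantum multiplication by divisors
on $\Hb_m(S)$ in terms of the corresponding affine Lie algebra. Their operators
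define a flat connection, the quantum differential equation, whose solutions are
generating functions of genus $0$ descendent invariants. The connection depends
on equivariant parameters, and the weight of the symplectic form is called its
\emph{level}. At integer level the monodromy is abelian \cite[\S 7.2]{MOb}.

This paper is about the size of the monodromy group at the other levels. The
first measure of size is the Zariski closure, which controls the algebraic
relations among the solutions. We show that for general parameters it contains
the special linear group.

At rational level there is a much finer question. The monodromy should then lie
in a unitary group over a ring of cyclotomic integers. One asks whether it has
finite index there, or is \emph{thin} in the sense of \cite{Sa}. This is rarely
easy to decide, even from explicit generators. For the quantum differential
equation of the quintic threefold, which has rank $4$, the group is thin
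\cite{BT}.

Our main theorem says that Hilbert schemes behave in the opposite way. Assume
that $m\ge 2$ and that $S$ has at least two exceptional curves. Work
equivariantly for a $\CC^*$-action that fixes one of these curves pointwise; in
types $D$ and $E$ this is the scaling action, the only one available. Then, for
all but finitely many levels in $\QQ/\ZZ$, the monodromy group contains a finite
index subgroup of an integral special unitary group of the whole solution space.

This falls short of a complete determination of the group in three ways. First,
what we prove is the lower bound. The matching upper bound,
Corollary~\ref{cor:arith}, is conditional on an announced theorem of
Bezrukavnikov and Okounkov. Second, we do not list the excluded levels. Third,
in type $A$ we treat only special directions in the two-dimensional torus.

\subsection{Relation to other work}

Earlier work describes generators of the monodromy. For $\Hb_m(\CC^2)$, the
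equation was analysed by Okounkov and Pandharipande \cite{OP} and by Smirnov
\cite{Sm}. For quiver varieties of affine type $A$, Zhu \cite{Zhu} identifies
the generators with $K$-theoretic wall-crossing operators. Bezrukavnikov and
Okounkov have announced that for every Nakajima variety the monodromy comes from
derived autoequivalences acting on equivariant $K$-theory \cite[\S 3.2]{Ok}.
These descriptions do not say how large the group is, and we know of no earlier
result on its arithmeticity for $m\geq 2$.

For $m=1$ and type $A$, the equation is a Lauricella system, of the kind studied
by Deligne and Mostow \cite{DM}. The closest precedents for our theorem are the
arithmeticity theorems of Venkataramana for the Burau representation with many
strands \cite{V14} and of Singh and Venkataramana for certain hypergeometric
groups \cite{SV}. We take from these papers the strategy of finding unipotent
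elements in a reflection subgroup whose invariant form is degenerate. In
\cite{V14} the number of strands grows with the order of the root of unity. Here
the degeneracy comes from the torus action and is present at all levels at once.
The use of reflections to control the Zariski closure follows Beukers and
Heckman \cite{BH}.

\section{Statement of theorems}

\subsection{Surfaces and roots}

Let $G\subset SL_2(\CC)$ be a nontrivial finite group, and let $S\to\CC^2/G$ be
the minimal resolution. Its exceptional curves $E_1,\dots,E_n$ give the simple
roots $\alpha_j=[E_j]$ of a root system of rank $n$. Let $T$ be the diagonal
torus in type $A$ and the group of scalars in types $D$ and $E$. We write
$t_1,t_2$ for its weights on $\CC^2$. The level is $t_1+t_2$; it is the sum of
the tangent weights at any fixed point of $S$.

A \emph{direction} is an element $\sigma\in\mathrm{Lie}(T)$ at which
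$t_1+t_2=1$ and $t_1t_2\neq0$. We say that $\sigma$ has \emph{weight one} if it
fixes some $E_j$ pointwise. In that case it generates an action of $\CC^*$ on
$S$. In types $D$ and $E$ there is a single direction. It has weight one, since
it fixes three points on the central curve. In type $A_n$ the directions of
weight one are
$$(t_1,t_2)=\Big(\frac{j}{n+1},\frac{n+1-j}{n+1}\Big),\qquad 1\le j\le n.$$

Fix a direction $\sigma$, and let $A$ be $H_T^*(S,\CC)$ specialized at $\sigma$.
Then
$$A=\CC\cdot 1\oplus\hh,\qquad \hh=\mathrm{Span}(\alpha_1,\dots,\alpha_n).$$
The localized integral $\int_S$ is defined on $A$ and has kernel $\hh$. For a
root $\alpha$ and $\gamma\in A$, put
$$(\alpha,\gamma)=-\int_S\alpha\gamma,\qquad
\pi_\alpha(\gamma)=(\alpha,\gamma)\,\alpha .$$
Thus $(\alpha,\alpha)=2$. We abbreviate $\pi_{\alpha_j}$ to $\pi_j$. Let
$\omega_j\in A$ be divisor classes with $\int_{E_l}\omega_j=\delta_{jl}$. The
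choice of their equivariant lifts changes the monodromy only by scalars, which
do not affect our statements.

\subsection{Fock space}

For a vector space $B$, let $\FF(B)$ be the symmetric algebra on
$\bigoplus_{k>0}B(-k)$, where $B(-k)$ is a copy of $B$ in degree $k$. Its part of
degree $m$ is
$$\FF(B)_m=\bigoplus_{\mu\vdash m}\FF(B)_\mu,\qquad
\FF(B)_\mu=\bigotimes_k\Sym^{m_k(\mu)}B,$$
where $m_k(\mu)$ is the number of parts of $\mu$ equal to $k$. For
$Y\in\End(B)$, let $\theta(Y)$ be the derivation
$$\theta(Y):\ \gamma(-k)\mapsto k\,(Y\gamma)(-k).$$

The Nakajima--Grojnowski operators \cite{Gr,Na} identify the equivariant
cohomology of $\Hb_m(S)$, specialized at $\sigma$, with
$$H=\FF(A)_m .$$
We write $H_\mu=\FF(A)_\mu$ and $N=\dim H$. The Poincar\'e pairing on $H$ is
nondegenerate. Cup product with the divisor $(1,\omega_j)$ is $\theta(\omega_j)$,
where $\omega_j$ acts on $A$ by multiplication \cite{Le}. The remaining divisor
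is $D=c_1(\OO_S^{[m]})$.

For a root $\alpha$ and $k>0$, let $\alpha(k)$ be the derivation of $\FF(A)$
that sends $\gamma(-l)$ to $k\delta_{kl}(\alpha,\gamma)$. The Frenkel--Kac
construction \cite{FK} identifies $\FF(\hh)_j$ with the space of weight
$\Lambda-j\delta$ in the basic representation of the affine Lie algebra. The
operators
$$C_{\alpha,k}=\begin{cases}e_{-\alpha}(k)\,e_\alpha(-k),&k\le0,\\
e_\alpha(-k)\,e_{-\alpha}(k),&k>0,\end{cases}$$
therefore act on $\FF(A)=\FF(\hh)\otimes\FF(\CC\cdot1)$. Multiplying the two
vertex operators gives
\begin{equation}\label{eq:vertex}
\sum_kC_{\alpha,k}\,x^k=\frac{x}{(1-x)^2}\left([y^0]\,
\exp\Big(\sum_{l>0}\frac{x^l-1}{l}\alpha(-l)y^l\Big)
\exp\Big(\sum_{l>0}\frac{1-x^{-l}}{l}\alpha(l)y^{-l}\Big)-1\right).
\end{equation}
In particular, $C_{\alpha,k}$ vanishes on $H$ when $|k|\ge m$.

\subsection{Quantum differential equation}

Let $q,s_1,\dots,s_n$ record the degrees of a curve with respect to
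$D,(1,\omega_1),\dots,(1,\omega_n)$. We use the coordinates
$$z_0=-q,\qquad z_j=(-q)^{1-m}s_j\quad(1\le j\le n).$$
The corresponding operators of cup product are $u_j=\theta(\omega_j)$ and
$u_0=D+(m-1)\sum_{j\geq1} u_j$.

By homogeneity, quantum multiplication by divisors at the parameter $t\sigma$,
which has level $t\ne0$, is conjugate to $t$ times its value at $\sigma$. So the
quantum differential equation at level $t$ is $d\psi=t\,\Phi\,\psi$ for a fixed
form $\Phi$. The theorem of Maulik and Oblomkov states that
\begin{equation}\label{eq:Phi}
\Phi=\sum_{j=0}^nu_j\frac{dz_j}{z_j}
+\sum_{\alpha>0}\sum_{|k|<m}C_{\alpha,k}\,d\log(1-z_0^ks^\alpha)
+\sum_{k=2}^mkL_k\,d\log\frac{1-z_0^k}{1-z_0},
\end{equation}
where $L_k$ acts on $H_\mu$ by $m_k(\mu)$. See \cite[\S 2.6]{MOb} for type $A$
and \cite[\S 7.3]{MOb} for types $D$ and $E$; compare
\cite[Theorem 10.2.1]{MOk}. Of the last sum we use only that it is a form in
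$z_0$ with poles at roots of unity other than $1$.

Let $\UU\subset(\CC^*)^{n+1}$ be the complement of the poles of $\Phi$. Let $V$
be the space of local solutions at a base point, and let
$$\rho_t:\pi_1(\UU)\to GL(V)$$
be the monodromy representation, with image $\Gamma_t$. Its traces are entire
functions of $t$. Quantum multiplication is self-adjoint for the Poincar\'e
pairing, so $\rho_{-t}$ is dual to $\rho_t$:
\begin{equation}\label{eq:dual}
\tr\rho_t(\gamma^{-1})=\tr\rho_{-t}(\gamma).
\end{equation}

\subsection{Main results}

\begin{thm}\label{thm:dense}
Let $m,n\ge1$ and let $\sigma$ be any direction. For all $t$ outside a discrete
subset of $\CC$, the Zariski closure of $\Gamma_t$ contains $SL(V)$.
\end{thm}

Throughout the paper we write $\xi=e^{2\pi\ii t}$. For rational $t$, put
$K=\QQ(\xi)$ and $\OO=\ZZ[\xi]$. Let $h$ be a nondegenerate Hermitian form on a
$K$-vector space, linear in the first variable. We write $SU(h,\OO)$ for the
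stabilizer in $SU(h)$ of an $\OO$-lattice. Up to commensurability it does not
depend on the lattice. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $m,n\ge2$ and let $\sigma$ have weight one. There is an integer $d_0$ with
the following property. If $t$ is rational with denominator $d>d_0$, then $V$ has
a $K$-form $V_K$, with a nondegenerate Hermitian form $h$ of Witt index at least
$m$, such that $\Gamma_t$ contains a subgroup of finite index in $SU(h,\OO)$.
\end{thm}

The theorem of Bezrukavnikov and Okounkov stated in \cite[\S 3.2]{Ok} identifies
the monodromy with an action on the equivariant $K$-theory of $\Hb_m(S)$. For
$\sigma$ of weight one, this is a free $\ZZ[\xi^{\pm1}]$-module. Their theorem
thus has the following consequence.
\begin{itemize}
\item[(Z)] For $\gamma$ in the commutator subgroup of $\pi_1(\UU)$, the function
$\tr\rho_t(\gamma)$ lies in $\ZZ[\xi^{\pm1}]$.
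\end{itemize}
We have not seen a proof of their theorem in this generality, so we keep (Z) as
a hypothesis. It is used only in the next statement.

\begin{cor}\label{cor:arith}
Assume {\rm(Z)}. In the situation of Theorem~\ref{thm:main}, the commutator
subgroup of $\Gamma_t$ is commensurable with $SU(h,\OO)$.
\end{cor}

\subsection{Overview of proof}

We work with a subgroup of $\pi_1(\UU)$ generated by $n+2$ explicit loops, and
study it in three regions. On the divisor $q=-1$, the equation splits into
tensor products of the equation of the surface $S$ at levels $t,2t,\dots,mt$.
Near the point $(q,s)=(-1,1)$, it is the Casimir connection of the affine Lie
algebra. Comparing the two shows that our subgroup is defined over $\QQ(\xi)$.

The third region is a coordinate axis, which corresponds to the lines in the
projective space $\Sym^mE\subset\Hb_m(S)$ for an exceptional curve $E$. When $E$
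meets the fixed curve, the equation on this axis can be solved by beta integrals.
We find an $m$-dimensional isotropic subspace, and unipotent elements adapted to
it. For $m\ge2$ there are enough of these to generate an arithmetic group.

Section~\ref{sec:prelim} contains the group theory. In Section~\ref{sec:op} we
study the residues of $\Phi$, and in Section~\ref{sec:geo} the three regions. The
theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Reflections and Zariski density}

A \emph{reflection} with root $x$ and eigenvalue $\lambda\ne0,1$ is an operator
$1+(\lambda-1)\,x\otimes f$, where $f(x)=1$. The first two lemmas are standard.

\begin{lem}\label{lem:rankone}
A Lie subalgebra $\mathfrak g\subset\gl(W)$ that acts irreducibly and contains
an operator of rank one with nonzero trace is all of $\gl(W)$.
\end{lem}

\begin{proof}
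We may take the operator to be $x\otimes f$ with $f(x)=1$. Its adjoint action
gives a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak
g_1$, with $\mathfrak g_{-1}=W'\otimes f$ for some $W'\subset\ker f$. The subspace
$\CC x\oplus W'$ is invariant under each of the three pieces, so $W'=\ker f$.
Dually, $\mathfrak g_1$ contains $x\otimes f'$ whenever $f'(x)=0$. These
operators and $x\otimes f$ generate $\gl(W)$.
\end{proof}

\begin{lem}\label{lem:jordan}
For $N\ge2$ there is a constant $c_N$ with the following property. Suppose that
$\Gamma\subset GL_N(\CC)$ acts irreducibly on $\sll_N$ and contains a reflection
of order greater than $c_N$, possibly infinite. Then the Zariski closure of
$\Gamma$ contains $SL_N$.
\end{lem}

\begin{proof}
The Lie algebra of the closure of the image of $\Gamma$ in $PGL_N$ is an
invariant subspace of $\sll_N$. So this image is dense or finite. If it is dense,
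we conclude by taking commutators. If it is finite, then by Jordan's theorem its
preimage in $SL_N$ has an abelian normal subgroup of index at most some $c_N$.
The span of this subgroup is commutative and $\Gamma$-invariant, so it consists
of scalars. The image then has order at most $c_N$, a contradiction.
\end{proof}

\subsection{A criterion for arithmeticity}

Let $K\subset\CC$ be a nonreal cyclotomic field, and let $(V_K,h)$ be a
nondegenerate Hermitian space. We regard $SU(h)$ as an algebraic group over the
real subfield of $K$. A group $\Gamma$ of isometries of $V_K$ is \emph{full} in a
unipotent subgroup $M\subset SU(h)$ if it contains a finite index subgroup of the
integral points of $M$. This does not depend on the lattice. Hence $\Gamma$ is
then also full in $\gamma M\gamma^{-1}$ for $\gamma\in\Gamma$.

We use the following case of a theorem of Vaserstein, Raghunathan and
Venkataramana; see \cite{Ra,V94}, and \cite{V14} for this formulation.

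\begin{thm}\label{thm:RV}
Suppose that $h$ has Witt index at least $2$. If $\Gamma$ is full in the
unipotent radicals of two opposite proper rational parabolic subgroups of $SU(h)$,
then $\Gamma$ contains a finite index subgroup of $SU(h,\OO)$.
\end{thm}

For an isotropic plane $J\subset V_K$, let $Z(J)$ be the vector group of
operators $1+Y$ with $Y$ skew-adjoint and $YV_K\subset J$. It acts trivially on
$J^\perp$.

\begin{prop}\label{prop:criterion}
Let $\Gamma$ be a group of isometries of $V_K$ whose Zariski closure in
$GL(V_K\otimes_K\CC)$ contains the special linear group. If $\Gamma$ is full in
$Z(J)$ for some isotropic plane $J$, then $\Gamma$ contains a finite index
subgroup of $SU(h,\OO)$.
\end{prop}

\begin{proof}
Call $\gamma\in\Gamma$ \emph{general} if $h$ pairs $\gamma J$ and $J$ perfectly.
For such $\gamma$, the space $W_\gamma=J\oplus\gamma J$ is nondegenerate of Witt
index $2$. The groups $Z(J)$ and $Z(\gamma J)$ are the unipotent radicals of
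opposite parabolic subgroups of $SU(W_\gamma)$, which we extend by the identity
on $W_\gamma^\perp$. By Theorem~\ref{thm:RV}, $\Gamma$ contains an arithmetic
subgroup of $SU(W_\gamma)$.

Fix a nonzero $x\in J$, and let $M_x$ be the unipotent radical of the stabilizer
of $Kx$ in $SU(h)$. Its centre lies in $Z(J)$, and its quotient by the centre is
$x^\perp/Kx$. By the first paragraph, the rational span of the image of
$\Gamma\cap M_x$ in this quotient contains $(W_\gamma\cap x^\perp)/Kx$ for every
general $\gamma$.

We claim that the spaces $W_\gamma\cap x^\perp$ span $x^\perp$. If not, they are
all orthogonal to some $y\notin Kx$. The linear forms $h(\cdot,x)$ and
$h(\cdot,y)$ are then dependent on $\gamma J$ for every general $\gamma$. This
dependence is the vanishing of a $2\times2$ determinant, and so is the failure of
$\gamma$ to be general. Both determinants are polynomials in the entries of
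$\gamma$, and neither vanishes identically on the special linear group. Their
product vanishes on $\Gamma$, which contradicts density.

Thus $\Gamma$ is full in $M_x$. By density there is $\gamma\in\Gamma$ with
$h(\gamma x,x)\ne0$. We conclude by applying Theorem~\ref{thm:RV} to $M_x$ and
$M_{\gamma x}$.
\end{proof}

\section{Operator calculations}\label{sec:op}

In this section $\sigma$ is any direction and $m,n\ge1$.

\subsection{Two residues}

For $\gamma\in A$, define $\mathsf h_j(\gamma)\in\FF(A)_j$ by
$$\sum_j\mathsf h_j(\gamma)y^j=\exp\sum_{l>0}\frac{\gamma(-l)y^l}{l}.$$
Given a root $\alpha$, put
$$v=\mathsf h_m(-\alpha)\in H,\qquad
\varphi=[y^m]\exp\Big(-\sum_{l>0}\frac{\alpha(l)y^l}{l}\Big):H\to\CC .$$

\begin{lem}\label{lem:residues}
As operators on $H$,
$$\sum_kC_{\alpha,k}=\theta(\pi_\alpha),\qquad C_{\alpha,1-m}=v\otimes\varphi .$$
We have $\varphi(v)=m+1$ and $\theta(\pi_\alpha)v=2m\,v$. For every $\mu\vdash m$,
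the component of $v$ in $H_\mu$ and the restriction of $\varphi$ to $H_\mu$ are
nonzero.
\end{lem}

\begin{proof}
Let $x\to1$ in \eqref{eq:vertex}. A term with $j$ Heisenberg operators vanishes
to order $j$, so the limit is $\sum_{l>0}\alpha(-l)\alpha(l)=\theta(\pi_\alpha)$.
On $H$, the lowest power of $x$ inside the large parentheses is $x^{-m}$, and its
coefficient is $v\otimes\varphi$.

The vector $v$ is a combination of all the monomials $\prod_l\alpha(-\mu_l)$,
$\mu\vdash m$, with nonzero coefficients. On such a monomial
$\theta(\pi_\alpha)$ acts by $2m$, and $\varphi$ takes the value
$(-2)^{\ell(\mu)}$. It follows that $\varphi(v)=[y^m](1-y)^{-2}=m+1$.
\end{proof}

\subsection{Generation}

\begin{lem}\label{lem:fock}
Let $\dim B\ge2$. Suppose that $Y_1,\dots,Y_l\in\End(B)$ act irreducibly, and
that $Y_1$ has rank one and nonzero trace. Then the spaces $\FF(B)_\mu$,
$\mu\vdash m$, are irreducible and pairwise nonisomorphic under
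$\theta(Y_1),\dots,\theta(Y_l)$.
\end{lem}

\begin{proof}
Let $\mathfrak l\subset\gl(B)^m$ be the Lie algebra generated by the tuples
$(Y_a,2Y_a,\dots,mY_a)$. By Lemma~\ref{lem:rankone}, it surjects onto each factor
of $\mathfrak{pgl}(B)^m$. Its image in a pair of factors is therefore the whole
product or the graph of an automorphism. The second case is impossible, because
$\ad(kY_1)$ and $\ad(k'Y_1)$ have different eigenvalues for $k\ne k'$.

A subalgebra of a product of simple Lie algebras that surjects onto each pair of
factors is the whole product \cite{Ri}. Hence $[\mathfrak l,\mathfrak
l]=\sll(B)^m$. The modules $\bigotimes_k\Sym^{m_k(\mu)}B$ over this algebra are
irreducible and pairwise nonisomorphic.
\end{proof}

\begin{prop}\label{prop:gl}
For any $i$, the operators $\theta(\omega_i)$,
$\theta(\pi_1),\dots,\theta(\pi_n)$ and $C_{\alpha_i,1-m}$ generate the Lie
algebra $\gl(H)$.
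\end{prop}

\begin{proof}
We first check that $\omega_i,\pi_1,\dots,\pi_n$ act irreducibly on $A$. The
common kernel of the $\pi_j$ is $\CC\cdot1$, which is not preserved by
$\omega_i$. A nonzero invariant subspace therefore contains some $\alpha_j$. It
then contains $\hh$, because the Dynkin diagram is connected. Finally,
$\omega_i\alpha_i\notin\hh$, because its integral is $1$.

By Lemma~\ref{lem:fock}, a subspace of $H$ invariant under our operators is a sum
of some of the $H_\mu$. If it is nonzero, then $\varphi$ does not vanish on it.
So it contains $v$, and hence every $H_\mu$. Now apply Lemma~\ref{lem:rankone} to
$v\otimes\varphi$.
\end{proof}

\section{Geometric calculations}\label{sec:geo}

\subsection{Loops}

If $\alpha>0$ has height $\mathrm{ht}(\alpha)$ and $|k|<m$, then
$$z_0^ks^\alpha=z_0^{\,k+(m-1)\mathrm{ht}(\alpha)}z^\alpha$$
is a monomial in $z_0,\dots,z_n$ with nonnegative exponents. It involves only
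$z_j$ precisely when $(\alpha,k)=(\alpha_j,1-m)$, and it then equals $z_j$. The
contractible set
$$\RR=\{0<z_0\le1,\quad 0<z_1,\dots,z_n<1\}$$
therefore lies in $\UU$. We use it as the base point.

Fix an index $i$ with $1\le i\le n$, and write $E=E_i$, $\alpha=\alpha_i$ and
$\omega=\omega_i$. We define loops along which only one coordinate moves:
\begin{itemize}
\item $g$: the coordinate $z_i$ goes once around $0$, with constant modulus;
\item $r$: with $z_0<1$, the coordinate $z_i$ approaches $1$ along the real axis,
goes once around it, and returns;
\item $R_j$, for $1\le j\le n$: with $z_0=1$, the coordinate $z_j$ does the same.
\end{itemize}
Let
$$\mathsf B=\langle g,R_1,\dots,R_n\rangle\ \subset\
\mathsf G=\langle g,R_1,\dots,R_n,r\rangle\ \subset\ \pi_1(\UU).$$
We denote a loop and its monodromy by the same letter. Evaluation at a point of
$\RR$ with $z_0=1$ identifies $V$ with $H$. By Lemma~\ref{lem:residues}, up to
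terms of order $t^2$,
\begin{equation}\label{eq:first}
g=1+2\pi\ii t\,\theta(\omega),\qquad R_j=1+2\pi\ii t\,\theta(\pi_j),\qquad
r=1+2\pi\ii t\,v\otimes\varphi .
\end{equation}
If $(m+1)t\notin\ZZ$, then $r$ is conjugate to $\exp(2\pi\ii t\,v\otimes\varphi)$.
It is thus a reflection, which we write as
$$r=1+(\lambda-1)\,x\otimes f,\qquad\lambda=\xi^{m+1}.$$

\begin{lem}\label{lem:commute}
In $\pi_1(\UU)$, the loop $g$ commutes with $R_j$ for $j\ne i$, and $r$ commutes
with $R_i$.
\end{lem}

\begin{proof}
For the first claim, take $z_0=1$ and take all the other coordinates except $z_j$
to be small. The product of the two loops is then a torus in $\UU$.

For the second, work near $z_0=z_i=1$, with the other coordinates fixed in
$(0,1)$. The poles are the lines $\log z_i+k\log z_0=0$, for $0\le k\le 2m-2$.
Both loops lie in the complement of these lines in a small ball. There $R_i$ is an
orbit of the scalar circle action, so it is central.
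\end{proof}

\subsection{The divisor $q=-1$}

Write $\rho_t^S$ for the monodromy when $m=1$. It acts on $A$, and in this case
$r=R_i$. By Lemma~\ref{lem:residues}, the restriction of $\Phi$ to $z_0=1$ is
$$\theta\Big(\sum_{j=1}^n\omega_j\frac{dz_j}{z_j}
+\sum_{\beta>0}\pi_\beta\,d\log(1-z^\beta)\Big).$$
The form inside the parentheses is $\Phi$ for $m=1$. Since $\theta(Y)$ acts on
$A(-k)$ by $kY$, we obtain the following.

\begin{lem}\label{lem:orbifold}
The group $\mathsf B$ preserves each $H_\mu$, and acts on it by
$\bigotimes_k\Sym^{m_k(\mu)}\rho^S_{kt}$. \qed
\end{lem}

\subsection{A coordinate axis}\label{sec:axis}

For the rest of Section~\ref{sec:geo}, assume that $n\ge2$ and that $\sigma$ has
weight one. We still allow $m=1$. Choose $i$ so that $E$ is adjacent to the
pointwise fixed curve, and let $p$ be their intersection point. At $p$, the
tangent weight of $E$ is $1$ and its normal weight is $0$. Let $p'$ be the other
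fixed point of $E$. Localization on $E$ gives
$$\alpha=[p]-[p'],\qquad(\alpha,[p])=0.$$
Choose the lift of $\omega$ with $\omega|_{p'}=0$. Then $\omega|_p=1$. Since
$\omega$ has degree zero on the other exceptional curves, its eigenvalues on $A$
are $0$ and $1$.

We can now write
$$v=\sum_{j=0}^mv_j,\qquad v_j=\mathsf h_j(-[p])\,\mathsf h_{m-j}([p'])\neq0 .$$
The derivations $\alpha(l)$ kill the generators $[p](-k)$. Therefore
\begin{equation}\label{eq:vj}
\theta(\omega)v_j=jv_j,\qquad\varphi(v_0)=m+1,\qquad\varphi(v_j)=0\quad(j\ge1).
\end{equation}

Call $t$ \emph{nonresonant} if $t,2t,\dots,(m+1)t\notin\ZZ$ and no two
eigenvalues of any $tu_j$ differ by a nonzero integer. The eigenvalues of $u_j$
differ by integers, as they come from the weights of a line bundle at the fixed
locus of $\CC^*$. So all small $t\ne0$ are nonresonant, and so are all rational
$t$ with large denominator.

\begin{prop}\label{prop:axis}
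Let $t$ be nonresonant. The root of $r$ is a sum $x=x_0+\dots+x_m$ of nonzero
vectors such that
$$gx_j=\xi^jx_j\quad(0\le j\le m),\qquad f(x_j)=0\quad(1\le j\le m).$$
\end{prop}

\begin{proof}
Write $z=z_i$, and let $z'$ denote the other coordinates. We keep $z$ in a compact
region that contains the two loops, and take $z'$ small. By flatness and
nonresonance, there is a unique holomorphic gauge transformation, equal to $1$ at
$z'=0$, that brings the $z'$-part of $t\Phi$ to the form
$\sum_{j\ne i}tu_j\,dz_j/z_j$. The new coefficient $Y$ of $dz$ satisfies
$z_j\,\partial Y/\partial z_j=t[u_j,Y]$ for $j\neq i$. By nonresonance again, $Y$
does not depend on $z'$. Hence $g$ and $r$ are simultaneously conjugate to the
monodromies around $0$ and $1$ of
$$\frac{d\psi}{dz}=t\Big(\frac{\theta(\omega)}{z}
+\frac{v\otimes\varphi}{z-1}\Big)\psi .$$

By \eqref{eq:vj}, this system has the solutions $z^{jt}v_j$ for $j\ge1$, which
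are fixed by $r$. It also has the solution $\sum_{j=0}^m\psi_jv_j$, where
$$\psi_0=(1-z)^{(m+1)t},\qquad
\psi_j=z^{jt}\int_1^zy^{-jt}\psi_0'(y)\,dy\quad(j\ge1).$$
The integral is taken term by term at $y=1$. Near $z=1$, this solution is
$(1-z)^{(m+1)t}$ times a holomorphic function, so we may take it as the root $x$.

Near $z=0$, the function $\psi_j$ is the sum of a holomorphic function and
$\kappa_jz^{jt}$. The constant is the beta integral
$$\kappa_j=(m+1)t\int_0^1y^{-jt}(1-y)^{(m+1)t-1}dy
=\frac{\Gamma(1-jt)\,\Gamma(1+(m+1)t)}{\Gamma(1+(m+1-j)t)},$$
understood by analytic continuation in $t$. It is finite and nonzero. Put
$x_j=\kappa_jz^{jt}v_j$ for $j\ge1$. The remainder $x_0$ is nonzero and
holomorphic at $z=0$, so it is fixed by $g$.
\end{proof}

\subsection{The Casimir connection}

We say that a function of $t$ is \emph{rational} if it belongs to $\QQ(\xi)$,
where $\xi=e^{2\pi\ii t}$ is now a variable.

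We use the following form of the theorem of Appel and Toledano Laredo \cite{ATL}.
Take an integrable highest weight module of a symmetrizable Kac--Moody algebra.
On each of its weight spaces, consider the normally ordered Casimir connection
$$d-t\sum_{\beta>0}e_{-\beta}e_\beta\,\frac{d\beta}{\beta},$$
where the sum runs over dual bases of the root spaces. Up to a character, its
monodromy over $\CC[[t]]$ is equivalent to the action of the pure braid group on
the same weight space of the quantum module. This action is given by Lusztig's
operators $T_j$ \cite{Lu}, with quantum parameter $\nu=e^{\pi\ii t}$.

\begin{lem}\label{lem:casimir}
The trace of any word in $R_1,\dots,R_n,r$ is rational.
\end{lem}

\begin{proof}
These loops can be drawn in any neighbourhood of the point $z=(1,\dots,1)$. In
logarithmic coordinates there, $\Phi$ is the sum of a holomorphic form and the
scale-invariant form
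$$\Phi_0=\sum_{\beta>0}\sum_kC_{\beta,k}\,d\log(\log s^\beta+k\log z_0).$$
Shrinking a loop does not change its trace, so we may replace $\Phi$ by $\Phi_0$.
We may also push the loops into a slice on which $\log z_0$ is a nonzero
constant. On this slice, $\Phi_0$ gives a direct sum of Casimir connections of the
affine Lie algebra, on the weight spaces $\FF(\hh)_j$ with $j\le m$. The imaginary
roots do not contribute, since $\delta$ is constant on the slice.

Consider one summand. The pure braid group is generated by meridians of the root
hyperplanes. A meridian has eigenvalues in $\nu^{2\ZZ}$ under the monodromy, and
in $\pm\nu^{\ZZ}$ under Lusztig's action. The character relating the two actions
thus takes values in $\pm\nu^\ZZ$, and all traces lie in $\QQ(\nu)$.

It remains to show that they are even in $\nu$. Let $\mathsf E_j,\mathsf F_j$ be
the Chevalley generators of the quantum affine algebra. Choose a bimultiplicative
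sign $\epsilon$ on the affine root lattice with
$\epsilon(\beta,\beta')\epsilon(\beta',\beta)=(-1)^{(\beta,\beta')}$. On the space
of weight $\Lambda-\beta$, put $l=(\Lambda-\beta,\alpha_j)$ and replace the
generators by
$$\epsilon(\alpha_j,\beta)\,\mathsf E_j,\qquad
(-1)^{l-1}\epsilon(\alpha_j,\beta+\alpha_j)\,\mathsf F_j .$$
Since $[l]_{-\nu}=(-1)^{l-1}[l]_\nu$, the new operators satisfy the commutation
relations with parameter $-\nu$. So they define the basic representation with that
parameter.

For $l\ge0$, the operator $T_j$ is
$\sum_a(-\nu^{\pm1})^a\mathsf F_j^{(a+l)}\mathsf E_j^{(a)}$, up to a factor in
$\pm\nu^\ZZ$; the case $l\le0$ is symmetric. When we pass to $-\nu$ and to the new
generators, the $a$-th term is multiplied by a sign independent of $a$ and by
$$(-1)^a\cdot(-1)^{(l-1)a}\cdot(-1)^{al}=1.$$
The three factors come from the coefficient, the generators and the divided
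powers. Hence the substitution $\nu\mapsto-\nu$ changes the monodromy only by a
character with values $\pm1$. This character is trivial, because the eigenvalues
of the meridians lie in $\nu^{2\ZZ}$.
\end{proof}

\subsection{Rationality of traces}

\begin{prop}\label{prop:traces}
For every $\gamma\in\mathsf G$, the function $\tr\rho_t(\gamma)$ lies in
$\QQ[\xi^{\pm1}]$.
\end{prop}

\begin{proof}
The traces are entire, so it is enough to prove that they are rational for small
$t\ne0$.

\emph{Step 1: the case $m=1$.} The operator $P_j=(R_j-1)/(\xi^2-1)$ is a
projection of rank one, and the eigenvalues of $g$ are $1$ and $\xi$. For $j\ne
i$, Lemma~\ref{lem:commute} shows that $gP_j=P_jg$ equals $P_j$ or $\xi P_j$.
Proposition~\ref{prop:axis} gives $f(g^lx)=1$, that is, $P_ig^lP_i=P_i$ for all
$l$. The trace of any word is therefore a $\ZZ[\xi^{\pm1}]$-linear combination of
traces of powers of $g$ and traces of products of the $P_j$. The former are
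rational, and so are the latter by Lemma~\ref{lem:casimir}.

In particular, for $b\in\mathsf B$ the function $a_t(b)=\tr(\rho_t^S(b)P_i)$ is
rational. By Lemma~\ref{lem:orbifold}, $\tr\rho_t(b)$ is rational for every $m$.

\emph{Step 2: the position of the root.} Now let $m$ be arbitrary. By
Lemma~\ref{lem:orbifold}, $R_i$ is semisimple, with eigenvalues among
$1,\xi^2,\dots,\xi^{2m}$. Its $\xi^{2m}$-eigenspace in $H_\mu$ is a line, spanned
by the product of the roots of the reflections $\rho^S_{\mu_lt}(R_i)$. Let $Q_\mu$
be the spectral projection of $H_\mu$ onto this line, extended by zero on the other
summands. For $b\in\mathsf B$, the function
$$F_\mu(b)=\tr(\rho_t(b)Q_\mu)=\prod_la_{\mu_lt}(b)$$
is rational.

Since $R_i$ commutes with $r$, both $x$ and $f$ are eigenvectors of $R_i$, with
the same eigenvalue. As $t\to0$, the projection $x\otimes f$ tends to
$v\otimes\varphi/(m+1)$. By \eqref{eq:first} and Lemma~\ref{lem:residues}, the
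eigenvalue is $1+2\pi\ii t\cdot2m+O(t^2)$. It must therefore be $\xi^{2m}$. Thus
$x=\sum_\mu Q_\mu x$ and $f=\sum_\mu fQ_\mu$, and so
\begin{equation}\label{eq:cmu}
f(bx)=\sum_{\mu\vdash m}c_\mu F_\mu(b)\qquad(b\in\mathsf B),
\end{equation}
where $c_\mu=f(Q_\mu x)$ does not depend on $b$.

\emph{Step 3: the $c_\mu$ are rational.} Since $n\ge2$, Lemma~\ref{lem:fock}
applies to $\pi_1,\dots,\pi_n$ acting on $\hh$. So for each $\mu$ there is a
noncommutative polynomial in the $\theta(\pi_j)$ that acts on $\FF(\hh)_{\mu'}$ by
$\delta_{\mu\mu'}$. Substitute $(R_j-1)/(2\pi\ii t)$ for $\theta(\pi_j)$ to obtain
an element $b_\mu$ of the group algebra. As $t\to0$, $Q_{\mu'}$ tends to a
projection onto the line spanned by $\prod_l\alpha(-\mu'_l)\in\FF(\hh)_{\mu'}$.
Hence $F_{\mu'}(b_\mu)\to\delta_{\mu\mu'}$.

For small $t$, the $F_\mu$ are thus linearly independent as functions on the
subgroup $\langle R_1,\dots,R_n\rangle$. For $b$ in this subgroup,
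$$f(bx)=\frac{\tr(br)-\tr(b)}{\lambda-1}$$
is rational by Lemma~\ref{lem:casimir}. Cramer's rule applied to \eqref{eq:cmu}
shows that the $c_\mu$ are rational. By \eqref{eq:cmu} again, $f(bx)$ is rational
for all $b\in\mathsf B$.

\emph{Step 4: arbitrary words.} Substitute $r^l=1+(\lambda^l-1)\,x\otimes f$ into
a word in $\mathsf B$ and $r$. Its trace becomes a polynomial over
$\ZZ[\lambda^{\pm1}]$ in the quantities $\tr(b)$ and $f(bx)$, with $b\in\mathsf B$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:dense}}\label{sec:dense}

We prove the statement for the subgroup $\rho_t(\mathsf G)$. By
Proposition~\ref{prop:gl}, the first order terms in \eqref{eq:first} act
irreducibly on $\sll(H)$. By Burnside's theorem, they generate $\End(\sll(H))$ as
an associative algebra. So for small $t\ne0$ the image of $\mathsf G$ spans this
algebra. Choose $\gamma_1,\dots,\gamma_l\in\mathsf G$ whose images form a basis for
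one such $t$. The entire function
$$\Delta(t)=\det\big(\tr_{\sll(V)}\rho_t(\gamma_a\gamma_b)\big)_{a,b}$$
is not identically zero. Wherever $\Delta(t)\ne0$, the group $\mathsf G$ acts
irreducibly on $\sll(V)$. Lemma~\ref{lem:jordan} then applies, unless $\xi^{m+1}$
is a root of unity of order at most $c_N$. The excluded values of $t$ form a
discrete set. \qed

\subsection{The Hermitian form}

We now assume the hypotheses of Theorem~\ref{thm:main}, and choose $i$ as in
Section~\ref{sec:axis}. The trace of $\gamma$ on $\sll(V)$ is
$\tr(\gamma)\tr(\gamma^{-1})-1$. By Proposition~\ref{prop:traces}, $\Delta$ is
therefore a nonzero Laurent polynomial in $\xi$. So we can choose $d_0\ge m^2$
such that every rational $t$ with denominator $d>d_0$ has the following
properties:
\begin{itemize}
\item $t$ is nonresonant;
\item $\Delta(t)\neq0$;
\item $\lambda=\xi^{m+1}$ has order greater than $c_N$.
\end{itemize}
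Fix such a $t$, and put $\Gamma=\rho_t(\mathsf G)$. By Section~\ref{sec:dense}, the
Zariski closure of $\Gamma$ contains $SL(V)$.

The group $\Gamma$ is irreducible and has traces in $K$. Its $K$-span is
therefore a central simple algebra, and a $K$-form of $\End(V)$. This algebra
contains the projection $x\otimes f=(r-1)/(\lambda-1)$ of rank one, so it is
split. Hence the $K$-span $V_K$ of $\Gamma x$ is a $K$-form of $V$.

By \eqref{eq:dual} and Proposition~\ref{prop:traces}, we have
$\tr(\gamma^{-1})=\overline{\tr(\gamma)}$ for $\gamma\in\Gamma$. So $V_K$ carries
a nondegenerate invariant sesquilinear form $h$, unique up to a scalar. The
eigenspaces of $r$ are orthogonal for $h$, so we can normalize $h(x,x)=1$. Then
$f=h(\cdot,x)$, and $h$ is Hermitian by uniqueness.

The vectors $x_j$ of Proposition~\ref{prop:axis} are the components of $x$ for the
distinct eigenvalues $\xi^j\in K$ of $g$. They therefore lie in $V_K$ and are
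mutually orthogonal. For $j\ge1$,
$$h(x_j,x_j)=h(x_j,x)=f(x_j)=0.$$
Thus $I=Kx_1\oplus\dots\oplus Kx_m$ is an isotropic subspace of dimension $m$,
orthogonal to $x$.

\subsection{Proof of Theorem \ref{thm:main}}

Put $W=Kx\oplus I$. Both $W$ and $I$ are invariant under $g$ and $r$. Let $M$ be
the group of isometries $u$ of $V_K$ such that
$$(u-1)V_K\subset W,\qquad(u-1)W\subset I,\qquad(u-1)I=0 .$$
It is normalized by $g$ and $r$. The formula $y(u)=ux-x$ defines a homomorphism
$y:M\to I$, and
\begin{equation}\label{eq:conj}
y(gug^{-1})=g\,y(u),\qquad y(r^{-1}ur)=\lambda\,y(u).
\end{equation}

For $u\in M$ and $w\in V_K$, the equation $h(uw,ux)=h(w,x)$ gives
$$(u-1)w\equiv-h(w,y(u))\,x\pmod I.$$
It follows that $(u-1)(u'-1)w=-h(w,y(u'))\,y(u)$, and that products of three such
factors vanish. So the commutator of $u,u'\in M$ is
\begin{equation}\label{eq:comm}
w\mapsto w+h(w,y(u))\,y(u')-h(w,y(u'))\,y(u).
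\end{equation}

The reflection $grg^{-1}$ has root
$$gx=x+\sum_{j=1}^m(\xi^j-1)x_j,$$
which is congruent to $x$ modulo $I$. Therefore $grg^{-1}r^{-1}$ lies in
$\Gamma\cap M$, and
\begin{equation}\label{eq:y}
y(grg^{-1}r^{-1})=(1-\lambda^{-1})\sum_{j=1}^m(\xi^j-1)x_j .
\end{equation}
Every coefficient in this sum is nonzero.

Let $I'\subset I$ be the $\QQ$-span of $y(\Gamma\cap M)$. By \eqref{eq:conj}, it
is a module over $\QQ[a,b]$, where $a$ acts by $g$ and $b$ acts by $\lambda$. This
ring acts on $Kx_j$ through $(a,b)\mapsto(\xi^j,\xi^{m+1})$. Let $\mathfrak m_j$ be
the kernel, which is a maximal ideal. Since $d>m^2$, the element $b-a^{m+1}$ lies
in $\mathfrak m_j$ only for $j=1$, and $b^m-a^{m+1}$ lies in $\mathfrak m_j$ only
for $j=m$. The residue fields of $\mathfrak m_1$ and $\mathfrak m_m$ are
$$\QQ(\xi,\xi^{m+1})=K,\qquad\QQ(\xi^m,\xi^{m+1})=K.$$
Applying the Chinese remainder theorem to the vector \eqref{eq:y}, we find that
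$$I'\supset J=Kx_1\oplus Kx_m .$$
Because $m\ge2$, the space $J$ is an isotropic plane.

The operators $h(\cdot,y)\,y'-h(\cdot,y')\,y$, with $y,y'\in J$, span over $\QQ$
all skew-adjoint operators with image in $J$. So \eqref{eq:comm} shows that
$\Gamma$ is full in $Z(J)$. By Proposition~\ref{prop:criterion}, the subgroup
$\Gamma\subset\Gamma_t$ contains a finite index subgroup of $SU(h,\OO)$. \qed

\subsection{Proof of Corollary \ref{cor:arith}}

Let $\Gamma'$ be the commutator subgroup of $\Gamma_t$. Since $h$ has Witt index
at least $2$, finite index subgroups of $SU(h,\OO)$ have Kazhdan's property (T),
and hence finite abelianization. By Theorem~\ref{thm:main}, $\Gamma'$ thus
contains a finite index subgroup $\Gamma''$ of $SU(h,\OO)$. The $K$-span of
$\Gamma''$ is $\End(V_K)$.

Let $\gamma\in\Gamma'$. By (Z), we have $\tr(\gamma\eta)\in\OO$ for all
$\eta\in\Gamma''$. The trace form is nondegenerate, so $\Gamma'$ lies in a finitely
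generated $\OO$-submodule of $\End(V_K)$. It therefore preserves a lattice. Write
$\gamma^*$ for the adjoint of $\gamma$ with respect to $h$. By (Z) and
\eqref{eq:dual},
$$\tr(\gamma^{-1}\eta^{-1})=\overline{\tr(\eta\gamma)}=\tr(\gamma^*\eta^{-1})
\qquad(\eta\in\Gamma'').$$
Hence $\gamma^*=\gamma^{-1}$. So $\Gamma'$ lies between $\Gamma''$ and the
stabilizer of a lattice in $SU(h)$. \qed

\section{Further directions}

\subsection{Remaining parameters}

The proof needs a compact curve adjacent to the fixed one, so it does not apply to
$S=T^*\mathbf P^1$ or to $\CC^2$. For the other rational parameters in type $A_n$,
the vanishing in \eqref{eq:vj} is not available, and we have no source of unipotent
elements. We do not know whether the monodromy is thin in these cases. It would
also be interesting to find the excluded denominators in Theorem~\ref{thm:main},
and the index in Corollary~\ref{cor:arith}.

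\subsection{Other symplectic resolutions}

The isotropic subspace $I$ has a geometric origin. The $\CC^*$-action has $m+1$
fixed points on the Lagrangian $\Sym^mE\cong\mathbf P^m$, and at $m$ of them the
normal bundle has a zero weight. The same situation can occur in other symplectic
resolutions. One may ask whether such a Lagrangian, together with Zariski density,
always forces the monodromy of the quantum connection to be arithmetic.

\end{document}
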